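\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Tt}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\id}{\operatorname{id}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Global linearization of torus flows]{Global analytic linearization of torus flows and fractional iterates of the logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a non-perturbative linearization theorem for analytic vector fields on $\Tt^d$, in every dimension. Under an explicit arithmetic condition on $\omega$, a vector field having $\omega$ in its rotation set is analytically conjugate to $\omega$ if and only if its flow has bounded derivative. The condition holds for all Diophantine vectors and for many exponentially Liouville ones. For $d\ge3$ we also locate the arithmetic threshold. Suppose that $|k\cdot\omega|\ge\exp(-|k|/\log^{[s]}|k|)$ for large $k$, where $\log^{[s]}$ is the $s$-th fractional iterate of the logarithm. The theorem holds if $s<1/(d-1)$. For every $s>1/(d-1)$ it fails for some Brjuno vector, even for an entire vector field that is $C^\infty$-conjugate to $\omega$.
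\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a real analytic vector field on $\Tt^d=\Rr^d/2\pi\Zz^d$, $d\ge2$, with flow $\phi^t$, and let $\omega\in\Rr^d$ be rationally independent. A \emph{conjugacy} between $X$ and $\omega$ is a homeomorphism $h=\id+u$ of $\Tt^d$ such that $\phi^t(h(x))=h(x+t\omega)$. The linearization problem asks when there is a conjugacy that is an analytic diffeomorphism.

The local problem, in which $X$ is close to $\omega$, goes back to Arnold and Moser \cite{Ar,Mo}. To describe the arithmetic involved, put
\[
\ell_j:=\max\Big\{1,\ \max_{0<|k|\le2^j}\log\frac1{|k\cdot\omega|}\Big\},
\qquad
\beta_j:=\sum_{i>j}\frac{\ell_i}{2^i},
\]
where $k\in\Zz^d$ and $|\cdot|$ is the $\ell_1$-norm. Brjuno's condition \cite{Br} is $\beta_0<\infty$, and it suffices for the local problem \cite{Ru,Po}. Argentieri and Corsi \cite{AC} weakened it for diffeomorphisms of higher-dimensional tori. Chevallier, Lopes Dias, Gaiv\~ao, Marnat and Moshchevitin \cite{CLGMM} recently expressed it through best approximations and proved a local theorem with explicit constants. They also raised the possibility of a global result, obtained by reduction to the local case.

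For circle diffeomorphisms the global theory is due to Herman and Yoccoz \cite{He79,Y84,Y02}, and the optimal condition $\mathcal H$ is strictly stronger than Brjuno's. In higher dimensions a hypothesis on the dynamics is unavoidable, since there are analytic diffeomorphisms of $\Tt^2$ with a Diophantine rotation vector and a positive Lyapunov exponent \cite{He83}. Fayad and Krikorian \cite[Question 1]{FK} therefore ask whether a conjugacy to a Diophantine translation, once it exists, must be regular.

Our first goal is a global theorem in every dimension. The dynamical hypothesis is a uniform bound on the first derivative of the flow, which is clearly necessary. We write $\rot(X)$ for the rotation set (Section~\ref{sec:prelim}).

\begin{theorem}\label{thm:main}
Let $d\ge2$ and let $\omega\in\Rr^d$ be a rationally independent vector such that
\begin{equation}\label{eq:G}
\liminf_{j\to\infty}\ \ell_j^{\,60d}\,\beta_j<\infty.
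\end{equation}
A real analytic vector field $X$ on $\Tt^d$ is analytically conjugate to $\omega$ if and only if
\begin{enumerate}
\item $\omega\in\rot(X)$, and
\item $\sup_{t\in\Rr}\|D\phi^t\|_{C^0}<\infty$.
\end{enumerate}
In particular, every bi-Lipschitz conjugacy between $X$ and $\omega$ is analytic.
\end{theorem}

There is no assumption on the size of $X-\omega$ or on the width of its domain of analyticity. Condition \eqref{eq:G} holds whenever $|k\cdot\omega|\ge c\exp(-|k|^\gamma)$ for some $c>0$ and $\gamma<1$, hence for all Diophantine vectors. For $d=2$ it admits frequencies outside $\mathcal H$, such as those with partial quotients $a_{n+1}=\lceil e^{\sqrt{a_n}}\rceil$ (see \cite{EFK}).

\medskip

Our second goal is to determine how much arithmetic the global problem requires. Define the increasing bijection $\A$ of $[0,\infty)$ by
\[
\A(t)=t\quad(0\le t\le1),\qquad \A(t)=1+\A(\log t)\quad(t\ge1).
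\]
For $s>0$ and large $t$, the \emph{fractional iterates of the logarithm} are
\[
\log^{[s]}t:=\A^{-1}(\A(t)-s).
\]
Thus $\log^{[1]}=\log$ and $\log^{[s]}\circ\log^{[s']}=\log^{[s+s']}$. Let $\DD_s$ be the set of rationally independent $\omega\in\Rr^d$ such that
\[
|k\cdot\omega|\ge\exp\Big(-\frac{|k|}{\log^{[s]}|k|}\Big)
\quad\text{for all but finitely many }k\in\Zz^d.
\]
These sets increase with $s$.

\begin{theorem}\label{thm:threshold}
\hfill
\begin{enumerate}
\item If $d\ge2$ and $s<\frac1{d-1}$, then Theorem~\ref{thm:main} applies to every $\omega\in\DD_s$.
\item If $d\ge3$ and $s>\frac1{d-1}$, then there are a Brjuno vector $\omega\in\DD_s$ and a real entire vector field $X$ on $\Tt^d$ which is $C^\infty$-conjugate to $\omega$ but not analytically conjugate to $\omega$.
\end{enumerate}
\end{theorem}

So the threshold depends on the dimension, and it is given by a compositional $(d-1)$-th root of the logarithm. For $d\ge3$ the bound $|k\cdot\omega|\ge c\exp(-|k|/\log^\gamma(2+|k|))$ is insufficient for every $\gamma$, although $\gamma>1$ already implies the Brjuno condition. In particular the local theorem has no global version for all Brjuno vectors, even if a smooth conjugacy is given in advance.

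We do not decide the case $s=1/(d-1)$, nor the sharpness of the threshold for $d=2$. We do not claim that \eqref{eq:G} is necessary for an individual $\omega$, and the exponent $60d$ has not been optimized.

The regularity theorems of KAM theory (e.g.\ \cite{SZ}) start from a $C^r$ conjugacy, with $r$ large in terms of the Diophantine exponent. To our knowledge Theorem~\ref{thm:main} is new for $d\ge3$ even when $\omega$ is badly approximable and the conjugacy is $C^1$. Its main ingredient is Proposition~\ref{prop:strip}, which needs no condition on small divisors: under (1) and (2), the complexified flow exists up to time $T$ on a strip of width $(\log T)^{-55d}$.

Several other steps use known ideas. Building a Lipschitz conjugacy from Birkhoff averages is due to Herman \cite[Chapter XIII]{He79}; see Arnaud and Xue \cite{AX} for flows. The invariant metric of Lemma~\ref{lem:metric} is a case of a classical theorem on bounded cocycles \cite{EJ,CNP}. The local step is the slowly convergent scheme of R\"ussmann and P\"oschel \cite{Ru,Po}. The proof of Theorem~\ref{thm:threshold}(1) is in the spirit of the inequalities between uniform and ordinary exponents of approximation \cite{MM}. In Theorem~\ref{thm:threshold}(2) the frequency is built together with the vector field, as in the method of Anosov and Katok \cite{AK}. The idea that each resonance prepares the next one comes from Yoccoz's examples \cite{Y02}. All these steps are proved below in the form we need.

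\medskip

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:dioph} contains the arithmetic, including Theorem~\ref{thm:threshold}(1). Theorem~\ref{thm:main} is proved in Section~\ref{sec:lin} and Theorem~\ref{thm:threshold}(2) in Section~\ref{sec:example}. The local step is in the appendix.

\section{Preliminaries}\label{sec:prelim}

We identify maps of $\Tt^d$ with their lifts. Let $D_\sigma:=\{z\in\Cc^d:\max_i|\im z_i|<\sigma\}$. For a periodic holomorphic function $f=\sum_kf_ke^{ik\cdot z}$ on $D_\sigma$ we use the norms
\[
\|f\|_\sigma:=\sup_{D_\sigma}|f|,\qquad |f|_\sigma:=\sum_k|f_k|e^{\sigma|k|}.
\]
Let $\Pi_K$ be the projection onto the modes $|k|<K$. If $0<\sigma'<\sigma\le1$, the bound $|f_k|\le C\|f\|_\sigma e^{-\sigma|k|}$ gives
\begin{equation}\label{eq:trunc}
\begin{split}
|f|_{\sigma/2}&\le C\sigma^{-d}\|f\|_\sigma,\\
\|f-\Pi_Kf\|_{\sigma'}&\le C\Big(K+\frac1{\sigma-\sigma'}\Big)^de^{-(\sigma-\sigma')K}\|f\|_\sigma .
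\end{split}
\end{equation}
We write $h^*X:=(Dh)^{-1}X\circ h$ and $\partial_\omega u:=Du\,\omega$.

The \emph{rotation set} $\rot(X)$ consists of all limits of $(\phi^{t_n}(x_n)-x_n)/t_n$ with $t_n\to+\infty$. It is unchanged by changes of coordinates of the form $\id+u$. If $\omega\in\rot(\omega+f)$, then the averages of $f$ along some orbit segments tend to zero. Hence
\begin{equation}\label{eq:mean}
|v|\le\sup_{\Tt^d}|f-v|\quad\text{for every }v\in\Rr^d.
\end{equation}

Finally, the pigeonhole principle gives $2^j\le Ce^{\ell_j}$, with $C=C(\omega)$.

\section{Diophantine approximations}\label{sec:dioph}

\subsection{Fractional iterates}

We have $\A'\le1$ everywhere, and $\A'(t)\le1/t$ for $t\ge1$. So for $C\ge1$ and $t\ge e^e$,
\begin{equation}\label{eq:Abel}
\A(t^C)-\A(t)=\A(\log\log t+\log C)-\A(\log\log t)\le\frac{\log C}{\log\log t}.
\end{equation}
It follows that, for each fixed $\delta>0$,
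\begin{equation}\label{eq:gap}
\A(y)\ge\A(x)+\delta,\ x\ge1\quad\Longrightarrow\quad x=y^{o(1)}\ \text{ as }y\to\infty.
\end{equation}
In particular $\log^{[s]}t=t^{o(1)}$. If $s<1$, then $\log^{[s]}t$ eventually exceeds every power of $\log t$.

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(1)]
Let $\omega\in\DD_s$ and choose $s<s'<s''<1/(d-1)$. Treating $|k|\le2^{i/2}$ and $|k|>2^{i/2}$ separately, we get
\[
\ell_i\le C+2^{i/2}+2^i/\log^{[s]}(2^{i/2}).
\]
By \eqref{eq:Abel} and \eqref{eq:gap}, for large $i$ we have $2^{-i}\ell_i\le(\log^{[s']}2^i)^{-2}$ and $\log^{[s']}2^i\ge i^2$. Thus, for large $j$,
\[
\ell_j\le2^j\qquad\text{and}\qquad\beta_j\le1/\log^{[s']}2^j.
\]
Suppose that \eqref{eq:G} fails. Then $\ell_j^{60d}\ge\log^{[s']}2^j$ for all large $j$, and \eqref{eq:Abel} gives
\[
\A(2^{j+1})\le\A(\ell_j)+s''.
\]
Take $j_0$ large, and let $j_{i+1}$ be the least $j$ with $\ell_j\ge2\ell_{j_i}$. Then
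\[
\A(\ell_{j_{i+1}})\le\A(2^{j_{i+1}})\le\A(2\ell_{j_i})+s''.
\]
So $Q:=2^{j_{d-1}}$ satisfies $\A(Q)\le\A(\ell_{j_0})+(d-1)s''+o(1)$ as $j_0\to\infty$. Since $(d-1)s''<1$, \eqref{eq:gap} gives $Q=\exp(o(\ell_{j_0}))$.

For $0\le i<d$ choose $k_i\in\Zz^d$ with $|k_i|\le Q$ and $|k_i\cdot\omega|=e^{-\ell_{j_i}}$. Let $k_{-1}=(1,0,\dots,0)$. By Cramer's rule these $d+1$ vectors satisfy a nontrivial relation $\sum x_ik_i=0$, with integers $|x_i|\le d!\,Q^d$. But $|k_i\cdot\omega|\le Ce^{-\ell_{j_0}}|k_{i-1}\cdot\omega|$ for every $i\ge0$. So the first nonzero term of $\sum x_i\,k_i\cdot\omega$ is larger in modulus than the sum of the others, a contradiction.
\end{proof}

\subsection{Return times}

Let $M$ be a large even integer. The \emph{$M$-blocks} are the intervals $[M^a,M^{a+1}]$ with $a=0,1,2,\dots$. Such a block is \emph{good} if $a\ge1$ and there is $t\in[M^{a-1},M^a]$ with $\dist(t\omega,2\pi\Zz^d)\le M^{-8}$. Otherwise it is \emph{bad}.

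\begin{lemma}\label{lem:blocks}
If $M$ is large in terms of $d$, there are at most $9d$ bad $M$-blocks.
\end{lemma}

\begin{proof}
Let $n(S)$ be the largest size of a subset of $[0,S]$ whose images $t\omega\in\Tt^d$ are at mutual distances greater than $M^{-8}$. The function $n$ is non-decreasing and $1\le n\le CM^{8d}$.

Suppose that the block with index $a\ge1$ is bad. Take an extremal subset for $S=M^{a-1}$ and translate it by $2iS$, for $0\le i<M/2$. Differences between points of distinct translates have modulus in $[S,MS]$. Hence $n(M^a)\ge(M/2)\,n(M^{a-1})$. For large $M$ this can happen at most $8d$ times.
\end{proof}

\section{Linearization}\label{sec:lin}

Throughout this section $\omega$ is rationally independent and $X$ is a real analytic vector field satisfying (1) and (2) of Theorem~\ref{thm:main}. Constants $c,C>0$ may depend on $X$ and $\omega$. Condition \eqref{eq:G} is used only in Section~\ref{sec:end}.

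\subsection{The real flow}

\begin{lemma}\label{lem:lip}
There is a bi-Lipschitz conjugacy $h=\id+u$ between $X$ and $\omega$. It is unique among conjugacies, up to composition on the right with a translation.
\end{lemma}

\begin{proof}
The periodic maps $\phi^t-\id$ are uniformly Lipschitz, so their oscillations are bounded. Hence $b(t)=\phi^t(0)$ satisfies $|b(t+t')-b(t)-b(t')|\le C$, and it stays at bounded distance from a linear function of $t$. By (1) this function is $t\omega$. So $|\phi^t-\id-t\omega|\le C$. The maps
\begin{equation}\label{eq:piT}
\pi_T:=\frac1T\int_0^T(\phi^t-t\omega)\,dt
\end{equation}
are uniformly Lipschitz. Along some sequence $T\to\infty$ they converge to a Lipschitz map $\pi$, with $\pi-\id$ periodic and $\pi\circ\phi^t=\pi+t\omega$.

Every orbit closure is mapped by $\pi$ onto $\Tt^d$, so its measure is at least some $c>0$. By (2), two orbit closures are equal or disjoint. There are therefore finitely many of them, and by connectedness there is only one. Thus the flow is minimal.

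Since $\pi$ is Lipschitz and onto, Rademacher's theorem and the area formula give a point $x_0$ where $D\pi$ exists and is invertible. Then $|\pi(y)-\pi(x_0)|\ge c|y-x_0|$ for $y$ near $x_0$. Transporting this inequality by the flow and using (2), we get
\[
|\pi(y)-\pi(x)|\ge c'|y-x|\quad\text{whenever }|y-x|\le c',
\]
for every $x$ in the orbit of $x_0$. By density it holds for all $x$. So $\pi$ is locally injective, and by invariance of domain it is a covering map. Being homotopic to the identity, it is a homeomorphism. Its inverse $h$ is Lipschitz.

If $h'$ is another conjugacy, then $\pi\circ h'-\id$ is invariant under the linear flow, hence constant.
\end{proof}

\begin{lemma}\label{lem:metric}
There is a continuous Riemannian metric $|\cdot|_x$ on $\Tt^d$ that is invariant under $\phi^t$.
\end{lemma}

\begin{proof}
By (2), the flow $(x,B)\mapsto(\phi^t(x),D\phi^t(x)B)$ on $\Tt^d\times\mathrm{GL}_d(\Rr)$ has a compact minimal set $\mathcal M$. This set projects onto $\Tt^d$. For $R\in\mathrm{GL}_d(\Rr)$ the right translate $\mathcal MR$ is also minimal, so it is equal to $\mathcal M$ or disjoint from it. The fibres of $\mathcal M$ are therefore cosets $BK$ of the compact group $K=\{R:\mathcal MR=\mathcal M\}$.

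Replacing $\mathcal M$ by a right translate, we may assume that $K\subset\mathrm O(d)$. For $(x,B)\in\mathcal M$, define $|y|_x$ to be the Euclidean length of $B^{-1}y$. This is well defined and invariant. It is continuous because $\mathcal M$ is compact.
\end{proof}

\subsection{The complexified flow}

Let $U(\sigma):=\{x+iy:|y|_x<\sigma\}$. We only consider $\sigma\le\sigma_0$, where $\sigma_0$ is small and $X$ is holomorphic on $U(3\sigma_0)$. We say that $\PP(T,\sigma)$ holds if every solution of $\dot z=X(z)$ starting in $U(\sigma)$ exists and stays in $U(2\sigma)$ for real $|t|\le T$. For $|t|\le1$ we have
\[
\phi^t(x+iy)=\phi^t(x)+iD\phi^t(x)y+O(|y|^2),
\]
so $\PP(1,\sigma_0)$ holds if $\sigma_0$ is small.

Fix $0<\theta<1/100$ such that $(1-2\theta)^{1980d^2}\ge2^{-1/2}$.

\begin{lemma}\label{lem:iso}
If $\sigma_0$ is small enough, then $\PP(T,\sigma)$ implies
\[
\phi^t(U(a\sigma))\subset U((a+\theta)\sigma),\qquad |t|\le T,\quad 0<a\le1-\theta.
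\]
Consequently $\PP(T,\sigma)$ implies $\PP(2T,(1-2\theta)\sigma)$.
\end{lemma}

\begin{proof}
Otherwise the inclusion fails along sequences $\sigma_n\to0$, $t_n$ and $a_n$, at points $x_n+i\sigma_ny_n$ with $|y_n|_{x_n}<a_n$. We may assume that $x_n\to x$ and $\phi^{t_n}(x_n)\to x'$ in $\Tt^d$, and that $y_n\to y$ and $a_n\to a$. The maps
\[
F_n(w):=\sigma_n^{-1}\big(\phi^{t_n}(x_n+\sigma_nw)-\phi^{t_n}(x_n)\big)
\]
vanish at $0$ and have bounded imaginary parts. So a subsequence converges on compact subsets of $\{|\im w|_x<1\}$ to a holomorphic map $F$.

By (2) and Lemma~\ref{lem:metric}, at each real $w$ the derivative $DF(w)$ is an isometry from $|\cdot|_x$ to $|\cdot|_{x'}$. A smooth map of $\Rr^d$ with this property is affine. So $F$ is a real linear isometry, and $|\im F(iy)|_{x'}=|y|_x\le a$. But the failure of the inclusions gives $|\im F(iy)|_{x'}\ge a+\theta$, a contradiction.

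The last assertion follows by applying the inclusion twice.
\end{proof}

A good return time allows a much longer extension, at the cost of a constant factor.

\begin{lemma}\label{lem:jump}
Let $M$ be large and $\sigma\ge M^{-1/2}$. Suppose that $\PP(T,\sigma)$ holds and that $\dist(t\omega,2\pi\Zz^d)\le M^{-8}$ for some $t\in[T/M,T]$. Then $\PP(MT,\sigma/8)$ holds.
\end{lemma}

\begin{proof}
Let $F=\phi^t-p$, where $p\in2\pi\Zz^d$ is nearest to $t\omega$. Since $F(h(x))=h(x+t\omega-p)$, we have $|F-\id|\le CM^{-8}$ on $\Rr^d$.

Let $x+iy\in U(\sigma/4)$. The disc $\{x+2\xi y:|\xi|<1\}$ lies in $U(\sigma)$. For each coordinate $l$, consider on this disc the holomorphic function
\[
\exp\big(i(F-\id)_l\big)-1.
\]
It is bounded by $C$, and by $CM^{-8}$ on the real diameter. In the upper half-disc, the harmonic measure of the diameter at $\xi=i\tau$ is $1-\frac4\pi\arctan\tau$. This exceeds $2/5$ for $0\le\tau\le1/2$. By the two-constants theorem the function is $O(M^{-16/5})$ on this segment. Hence $|F-\id|\le M^{-3}$ on $U(\sigma/4)$.

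It follows that for $z\in U(\sigma/8)$ and $0\le m\le M^2$, the point $F^m(z)$ is within $1/M$ of $z$. As $1/M\le\sigma M^{-1/2}$, it belongs to $U(\sigma/6)$. Every time in $[0,MT]$ has the form $mt+t'$, with $0\le m\le M^2$ and $0\le t'<t$. By Lemma~\ref{lem:iso}, the orbit of $z$ stays in $U(\sigma/4)$ up to time $MT$. The same argument with $-t$ handles negative times.
\end{proof}

\begin{proposition}\label{prop:strip}
For every large $T$, property $\PP(T,\sigma)$ holds for some $\sigma\in[(\log T)^{-55d},\sigma_0]$.
\end{proposition}

\begin{proof}
Let $M_i=2^{2^i}$, and let $I$ be the least index with $M_I\ge T$. Let $i_0$ be the least index with $M_{i_0}\ge2^{110dI}$. Then $2^{i_0}\le220dI$, and $i_0<I$ for large $T$.

Each $M_i$-block is the union of two $M_{i-1}$-blocks. Start from the $M_I$-block $[1,M_I]$ and split every bad block, stopping at level $i_0$. By Lemma~\ref{lem:blocks}, this divides $[1,M_I]$ into at most $18dI$ good blocks of levels $i\ge i_0$, and at most $9d$ bad blocks of level $i_0$.

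Starting from $\PP(1,\sigma_0)$, we cross these blocks from left to right. A good block is crossed with Lemma~\ref{lem:jump}, which divides the width by $8$. A bad block is crossed by $2^{i_0}$ applications of Lemma~\ref{lem:iso}. So the width never falls below
\[
\sigma_0\,8^{-18dI}(1-2\theta)^{9d\cdot220dI}\ge\sigma_0\,2^{-(54d+1/2)I}.
\]
For large $I$ this exceeds $2^{-55dI}\ge M_{i_0}^{-1/2}$, so each use of Lemma~\ref{lem:jump} is justified. Since $2^I\le2\log_2T$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: main}}\label{sec:end}\label{thm: main}

Conditions (1) and (2) are clearly necessary. Assume that they hold. Let $h=\id+u$ be given by Lemma~\ref{lem:lip}, normalized so that $u$ has mean zero, and let $\pi=h^{-1}$.

Let $j\to\infty$ along a sequence for which $\beta_j\le C\ell_j^{-60d}$. Put $T=e^{(d+3)\ell_j}$ and take $\sigma$ from Proposition~\ref{prop:strip}. Since $i\le C\ell_i$ for all $i$,
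\begin{equation}\label{eq:tail}
\sum_{i>j}2^{-i}(i+\ell_i)\le C\beta_j=o(\sigma).
\end{equation}

We first show that the map $\pi_T$ of \eqref{eq:piT} is a good change of coordinates. We have
\[
\pi_T(h(x))-x=\frac1T\int_0^Tu(x+t\omega)\,dt.
\]
The Lipschitz function $u$ is within $Cj2^{-j}$ of a Fej\'er mean that involves only modes $0<|k|\le2^j$. Each of these modes contributes at most $Ce^{\ell_j}/T$ to the average. By \eqref{eq:tail},
\[
\|\pi_T-\pi\|_{C^0}\le Cj2^{-j}+C2^{jd}e^{\ell_j}/T=o(\sigma).
\]

On a strip $D_{c\sigma}$ we have $|\im\phi^t|\le C\sigma$ for $0\le t\le T$. After reducing $c$, the Borel--Carath\'eodory inequality gives
\[
|D\phi^t|\le C,\qquad|D^2\phi^t|\le C/\sigma,\qquad|\phi^t-\id-t\omega|\le C\quad\text{on }D_{c\sigma}.
\]
The first two bounds pass to $\pi_T$. For real $x$, a real unit vector $y$ and a small fixed $\eta>0$, Taylor's formula yields
\[
\eta\sigma\,|D\pi_T(x)y|\ge|\pi(x+\eta\sigma y)-\pi(x)|-o(\sigma)-C\eta^2\sigma\ge c'\eta\sigma .
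\]
So $(D\pi_T)^{-1}$ is bounded on $\Tt^d$, uniformly in $j$. Being a local diffeomorphism homotopic to the identity, $\pi_T$ is a diffeomorphism. By the inverse function theorem, its inverse extends holomorphically to a strip $D_{c_1\sigma}$, with values in $D_{c\sigma}$ and with $c_1$ independent of $j$.

Since $D\pi_T\,X=(\phi^T-\id)/T$, in the coordinates $\pi_T$ the vector field becomes $Y=\omega+f$ with $\|f\|_{c_1\sigma}\le C/T$. By \eqref{eq:trunc},
\[
|f|_{c_1\sigma/2}\le C\sigma^{-d}/T=o(2^{-j}e^{-\ell_j}).
\]
Together with \eqref{eq:tail}, this shows that Proposition~\ref{prop:local} applies to $Y$ for large $j$. Returning to the original coordinates, we obtain a real analytic map $H$, with $H-\id$ periodic, such that $DH\,\omega=X\circ H$.

The function $\pi\circ H-\id$ is invariant under the linear flow, hence constant. So $h$ is analytic. Being bi-Lipschitz, it is an analytic diffeomorphism. \qed

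\section{Smooth conjugacies that are not analytic}\label{sec:example}

We now prove Theorem~\ref{thm:threshold}(2). Fix $d\ge3$, and put
\[
\tau=\frac1{d-1},\qquad s>\tau,\qquad\delta=\frac1{10}\min\{\tau,s-\tau\}.
\]
The construction depends on a large parameter $R$. In this section constants $C$ depend only on $d$ and $s$. The symbol $o(1)$ denotes quantities that tend to $0$ as $R\to\infty$, uniformly in the step $n$.

All vector fields have the form $\omega'+ve_d$, where $e_d=(0,\dots,0,1)$ and $v$ is scalar. For $H=\id+ue_d$ we have
\begin{equation}\label{eq:pull}
H^*(\omega'+ve_d)=\omega'+\frac{v\circ H-\partial_{\omega'}u}{1+\partial_du}\,e_d.
\end{equation}

At step $n$ the conjugacy acquires a small oscillation with frequency vector $p_n$. Its harmonics allow an analytically small perturbation to excite a new vector $p_{n+1}$, nearly parallel to $p_n$. We then choose the small divisor at $p_{n+1}$ so that the new oscillation has a prescribed amplitude.

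\subsection{The frequencies}

Fix a basis $p_1,\dots,p_d$ of $\Zz^d$ with positive entries. We shall choose integers $m_n$, for $n>d$, such that
\begin{equation}\label{eq:level}
|\A(m_n)-R-n\tau|\le\delta.
\end{equation}
Define
\[
p_n:=m_np_{n-1}+q_n,\qquad q_n:=m_np_{n+1-d}-p_{n-d},
\]
and let $P_n:=|p_n|$ and $\kappa_n:=p_n\cdot e_d$. Any $d$ consecutive vectors $p_n$ form a basis of $\Zz^d$.

By induction, the entries of $q_n$ lie between $1-C/m_n$ and $1$ times those of $m_np_{n+1-d}$. Since $\sum1/m_n=o(1)$, all entries of $p_n$ lie between $P_n/C$ and $P_n$. By \eqref{eq:gap} and \eqref{eq:level}, for $n>d$,
\begin{equation}\label{eq:growth}
m_n\le P_n\le m_n^{1+o(1)},\qquad P_n=m_{n+1}^{o(1)},\qquad\log P_{n+1}=P_n^{o(1)}.
\end{equation}
The last relation uses $2\tau\le1$, that is, $d\ge3$.

Put $\eps_1=1$ and $\eps_n=\eps_{n-1}/m_{n+d-1}$. Then $1/\eps_n=m_{n+d-1}^{1+o(1)}$. Again because $d\ge3$, we have $P_{n+1}=\eps_n^{-o(1)}$ for $n\ge2$. Define $\omega_n\in\Rr^d$ by
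\[
p_n\cdot\omega_n=\eps_n,\qquad p_{n+1}\cdot\omega_n=\dots=p_{n+d-1}\cdot\omega_n=0.
\]
The recursion for $p_{n+d}$ shows that $p_n\cdot\omega_{n+1}=\eps_n$. So the products of $\omega_{n+1}-\omega_n$ with the basis $p_n,\dots,p_{n+d-1}$ are $0,\eps_{n+1},0,\dots,0$. Cramer's rule gives
\begin{equation}\label{eq:domega}
|\omega_{n+1}-\omega_n|\le C\eps_{n+1}P_{n+d-1}^{d-1}\le\eps_{n+1}^{1-o(1)}\le\eps_n^3.
\end{equation}

\begin{lemma}\label{lem:div}
Let $n\ge2d$ and $|\omega'-\omega_n|\le\eps_n^2$. If $|k|\le P_{n+1}^2$ and $k\notin\Zz p_{n+1}$, then $|k\cdot\omega'|\ge\eps_n/2$.
\end{lemma}

\begin{proof}
Write $k=\sum_{i=n+2-d}^{n+1}x_ip_i$, with integers $|x_i|\le P_{n+1}^C$. By \eqref{eq:domega}, $p_i\cdot\omega'=(1+o(1))\eps_i$ for $i\le n$. Also $|p_{n+1}\cdot\omega'|\le P_{n+1}\eps_n^2$. For $n+2-d\le i<n$ we have $\eps_i/\eps_{i+1}=m_{i+d}\ge m_{n+2}$, which exceeds any fixed power of $P_{n+1}$. So the first nonzero term of $\sum x_i\,p_i\cdot\omega'$ dominates. Its index is at most $n$.
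\end{proof}

\subsection{The inductive hypothesis}

Given $a_n\in\Cc$ with $|a_n|<1$, write $\zeta=p_n\cdot z$ and define
\[
\Phi_n:=\id+\theta_ne_d,\qquad
\theta_n:=\frac i{\kappa_n}\Big(\log(1-a_ne^{i\zeta})-\log(1-\bar a_ne^{-i\zeta})\Big).
\]
This map acts on $e^{i\zeta}$ as a M\"obius transformation. A direct computation gives
\begin{equation}\label{eq:jac}
1+\partial_d\theta_n=\frac{1-|a_n|^2}{(1-a_ne^{i\zeta})(1-\bar a_ne^{-i\zeta})}
\end{equation}
and
\begin{equation}\label{eq:model}
\Phi_n^*(\omega_n+g_ne_d)=\omega_n,\qquad
g_n:=\frac{\eps_n}{\kappa_n}\,\frac{2|a_n|^2+a_ne^{i\zeta}+\bar a_ne^{-i\zeta}}{1-|a_n|^2}.
\end{equation}

At step $n\ge2d$ we use the abbreviations
\[
m=m_{n+1},\quad p=p_{n+1},\quad q=q_{n+1},\quad P=P_{n+1},\quad\eps=\eps_n,
\]
\[
\nu=\frac{q\cdot e_d}{\kappa_n},\qquad r=\frac{m+1}{m+\nu-1}.
\]
Since all entries are positive, $P=mP_n+|q|$. Moreover
\[
|q|\le mP_{n-1},\qquad\sqrt m\le\nu\le CmP_{n-1}/P_n,\qquad1/m\le1-r\le1/2.
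\]
We define $\sigma_n$ by $|a_n|e^{\sigma_nP_n}=r$.

The hypothesis at step $n$ is the following. The integers $m_l$ with $l\le n+d-1$ have been chosen and satisfy \eqref{eq:level}. There are a number $a_n$, a real trigonometric polynomial $v_n$, and a real analytic map $G_n=\id+\gamma_ne_d$ such that:
\begin{enumerate}
\item[(a)] $\frac12\le|a_n|e^{\sqrt{P_n}}\le2$ and $P_n^{2/3}\le\log(1/\eps_n)\le P_nP_{n-1}^{-1/3}$;
\item[(b)] $|\gamma_n|+|D\gamma_n|\le\sum_{d<i<n}1/P_i$ on $D_{1/P_{n-1}}$;
\item[(c)] the map $H_n:=G_n\circ\Phi_n=\id+u_ne_d$ satisfies
\[
H_n^*(\omega_n+v_ne_d)=\omega_n+f_ne_d,\qquad\|f_n\|_{\sigma_n}\le\eps_n^{3/2}.
\]
\end{enumerate}
To start, take $m_l=\lfloor\A^{-1}(R+l\tau)\rfloor$ for $d<l<3d-1$, and $m_{3d-1}=\lfloor\exp(P_{2d}^{3/4})\rfloor$. The hypothesis then holds for $n=2d$, with $a_n=e^{-\sqrt{P_n}}$, $G_n=\id$, $v_n=g_n$ and $f_n=0$.

Assume that it holds at step $n$. By (a) and \eqref{eq:growth},
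\[
\sigma_n=(1+o(1))P_n^{-1/2},\qquad P=|a_n|^{-o(1)},\qquad E:=\sigma_nP=(1+o(1))\,m\sqrt{P_n}.
\]
On $D_{\sigma_n}$ both $|a_ne^{i\zeta}|$ and $|\bar a_ne^{-i\zeta}|$ are at most $r$. Hence $\|\theta_n\|_{\sigma_n}\le C(\log m)/P_n$, and both $\Phi_n$ and $H_n$ map $D_{\sigma_n}$ into $D_{1/(4P_{n-1})}$. Put $w:=1/(1+\partial_du_n)$. By (b) and \eqref{eq:jac},
\[
\|w\|_{\sigma_n}\le C,\qquad\|Du_n\|_{\sigma_n}\le P^C,\qquad w=1+o(1)\ \text{ on }\Tt^d.
\]

\subsection{Elimination of non-resonant modes}

\begin{lemma}\label{lem:avg}
Let $f$ be real analytic with $\|f\|_{\sigma_n}\le3\eps^{3/2}$. Let $\mu\in\Rr$ with $|\mu|\le\eps^{3/2}$, and let $|\omega'-\omega_n|\le\eps^2$. There are $\lambda\in\Rr$, $c\in\Cc$ and a real trigonometric polynomial $\psi$, with
\[
|\lambda|\le\eps,\qquad|c|\le e^{-E},\qquad\|\psi\|_{\sigma_n/2}\le\eps^{1/3},
\]
such that $\Psi=\id+\psi e_d$ satisfies
\[
\Psi^*\big(\omega'+(f-\lambda w)e_d\big)=\omega'+\big(\mu+ce^{ip\cdot z}+\bar ce^{-ip\cdot z}+\varrho\big)e_d,
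\]
with $\|\varrho\|_{\sigma_n/10}\le e^{-7E/4}$. If $\Delta$ denotes differences between two sets of data $(f,\mu,\omega')$, then
\begin{equation}\label{eq:dc}
|\Delta c-(\Delta f)_p|\le P^Ce^{-E}\Big(\eps^{1/3}\|\Delta f\|_{\sigma_n}+|(\Delta f)_0|+|\Delta\mu|+|\Delta\omega'|\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi=\Pi_{2P}$ and $\sigma'=\sigma_n-1/P$. Unmarked norms are taken on $D_{\sigma'}$. To a real trigonometric polynomial $\chi=\Pi\chi$ we associate
\[
\lambda=\chi_0/w_0,\qquad c=\chi_p-\lambda w_p,\qquad g=\mu+ce^{ip\cdot z}+\bar ce^{-ip\cdot z},
\]
and the solution $\psi$, without the modes $0$ and $\pm p$, of
\[
\partial_{\omega'}\psi+g-\mu+\lambda\Pi w=\chi.
\]
By Lemma~\ref{lem:div}, $\|\psi\|\le P^C\|\chi\|/\eps$.

Let $S:=(f-\lambda w)\circ\Psi-\partial_{\omega'}\psi-(1+\partial_d\psi)g$. The equation $\Pi S=0$ is equivalent to
\[
\chi=\Pi f-\mu+\mathcal N,\qquad
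\mathcal N:=\Pi\big[f\circ\Psi-f-\lambda(w\circ\Psi-w)-g\,\partial_d\psi\big].
\]
We solve it in the ball $\|\chi\|\le\eps^{7/5}$. There $\|\psi\|\le P^C\eps^{2/5}$, which is much smaller than $1/P$. The projection $\Pi$ and the Cauchy estimates from $D_{\sigma_n}$ cost only powers of $P$. A change of $\omega'$ alters $\psi$ by at most $P^C\eps^{-3/5}|\Delta\omega'|$. Therefore
\[
\|\mathcal N\|\le P^C\eps^{9/5},\qquad
\|\Delta\mathcal N\|\le P^C\eps^{2/5}\big(\|\Delta\chi\|+\|\Delta f\|_{\sigma_n}+|\Delta\mu|\big)+|\Delta\omega'|.
\]
Since $P=\eps^{-o(1)}$, the contraction principle gives a unique solution $\chi$ in the ball. The bounds on $\lambda$, $c$ and $\psi$ follow.

By \eqref{eq:pull}, $\varrho=S/(1+\partial_d\psi)$. As $\|S\|\le1$ and $\Pi S=0$, \eqref{eq:trunc} gives $\|\varrho\|_{\sigma_n/10}\le P^Ce^{-9E/5}\le e^{-7E/4}$.

For two solutions, the Lipschitz estimate gives
\[
\|\Delta\mathcal N\|\le\eps^{1/3}(\|\Delta f\|_{\sigma_n}+|\Delta\mu|)+2|\Delta\omega'|.
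\]
Moreover
\[
\Delta c-(\Delta f)_p=(\Delta\mathcal N)_p-\frac{w_p}{w_0}\big((\Delta f)_0-\Delta\mu+(\Delta\mathcal N)_0\big).
\]
Since $|w_p|\le Ce^{-E}$ and $e^{-\sigma'P}=e^{1-E}$, we obtain \eqref{eq:dc}.
\end{proof}

\subsection{Exciting the next resonance}

\begin{lemma}\label{lem:test}
There are a real trigonometric polynomial $V$ and a number $\Lambda\ge2^{\sqrt m-1}$ such that $W:=(V\circ H_n)\,w$ satisfies
\[
|W_0|\le C,\qquad\|W\|_{\sigma_n}\le C\Lambda,\qquad|W_p|\ge\frac{\Lambda e^{-E}}{Cm}.
\]
Both $\Lambda$ and the norm $\|V\|_n$ on the strip $D_n$ are at most $\exp(mP_{n-1}^3/2)$.
\end{lemma}

\begin{proof}
By (b), the function $F:=\big(\cos(q\cdot z)(1+\partial_d\gamma_n)\big)\circ G_n^{-1}$ is holomorphic on $D_{1/(2P_{n-1})}$. It is bounded by $2e^{|q|}$ there, and by $2$ on $\Tt^d$. Let $V=\Pi_KF$ with $K=mP_{n-1}^{5/2}$. Then $\|V\|_n\le CK^de^{nK}$, which gives the required bound.

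By \eqref{eq:trunc}, $|V-F|\le1$ on $D_{1/(4P_{n-1})}$. So on $D_{\sigma_n}$ we have
\[
W=\frac{\cos(q\cdot\Phi_n)}{1+\partial_d\theta_n}+O(1)=\tfrac12(W^++W^-)+O(1).
\]
Here $W^-(z)=\overline{W^+(\bar z)}$ and, with $a=a_n$,
\[
W^+=e^{iq\cdot z}\,\frac{(1-ae^{i\zeta})^{1-\nu}(1-\bar ae^{-i\zeta})^{1+\nu}}{1-|a|^2}.
\]
In particular $W$ is bounded by $C$ on $\Tt^d$.

Put $\Lambda:=e^{\sigma_n|q|}(1-r)^{1-\nu}$. Then
\[
2^{\nu-1}\le\Lambda\le e^{|q|}m^\nu\le\exp(mP_{n-1}^2).
\]
At each point of $D_{\sigma_n}$, one of $|ae^{i\zeta}|$ and $|\bar ae^{-i\zeta}|$ is at most $|a|$, and the other is at most $r$. Since $\nu|a|\le1$ and $1-r\le1/2$, we get $\|W^\pm\|_{\sigma_n}\le C\Lambda$.

It remains to estimate the coefficient at $p=q+mp_n$. The function $W^-$ does not contribute, because $q$ and $p_n$ are linearly independent. Write $(1-x)^{1-\nu}=\sum_lb_lx^l$. The ratio of consecutive terms of $\sum b_lr^l$ is $r(\nu-1+l)/(l+1)$. It decreases with $l$, equals $1$ at $l=m$, and is at most $1-1/(4m)$ for $l>2m$. Hence
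\[
b_mr^m\ge(1-r)^{1-\nu}/(8m).
\]
On the contour $|ae^{i\zeta}|=r$ we have $(1-\bar ae^{-i\zeta})^{1+\nu}/(1-|a|^2)=1+O(m|a|^2)$. Cauchy's formula on this contour gives
\[
|W^+_p|\ge\Big(\frac{|a|}r\Big)^m(1-r)^{1-\nu}\Big(\frac1{8m}-Cm|a|^2\Big)\ge\frac{\Lambda e^{-E}}{9m}.
\]
In the last step we used $(|a|/r)^m=e^{-\sigma_nmP_n}=e^{\sigma_n|q|-E}$. The term $O(1)$ contributes $O(e^{-E})$ to $W_p$, which is negligible since $\Lambda\ge2^{\sqrt m-1}$.
\end{proof}

\subsection{The $n$-th step}

Let $\eta:=\exp(-mP_{n-1}^3)=e^{-o(E)}$. By Lemma~\ref{lem:test} and (a),
\[
\eta\|W\|_{\sigma_n}\le\eps^{3/2}\qquad\text{and}\qquad\eta\|V\|_n\le2^{-n}.
\]
Apply Lemma~\ref{lem:avg} to $(f_n\pm\eta W,0,\omega_n)$, and call the resulting coefficients $c^\pm$. By \eqref{eq:dc},
\[
|c^+-c^--2\eta W_p|\le P^Ce^{-E}\eta\,(\eps^{1/3}\Lambda+1)=o(\eta|W_p|).
\]
So for one of the two signs, which we fix from now on, the coefficient $c^0:=c^\pm$ satisfies
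\[
\eta e^{-E}\le|c^0|\le e^{-E}.
\]

\emph{Choice of the small divisor.} Let
\[
m_{n+d}:=\Big\lfloor\frac{\eps_ne^{-\sqrt P}}{\kappa_{n+1}|c^0|}\Big\rfloor .
\]
Since $\log(1/\eps_n)$, $\sqrt P$ and $\log\kappa_{n+1}$ are $o(E)$, both $\log m_{n+d}$ and $\log(1/\eps_{n+1})$ are equal to
\begin{equation}\label{eq:newm}
(1+o(1))E=(1+o(1))P_{n+1}P_n^{-1/2}.
\end{equation}
Define $a_{n+1}$ in the unit disc by $\kappa_{n+1}c^0=\eps_{n+1}a_{n+1}/(1-|a_{n+1}|^2)$. Then $|a_{n+1}|=(1+o(1))e^{-\sqrt P}$. So (a) holds at step $n+1$.

We check \eqref{eq:level} for $m_{n+d}$. By \eqref{eq:newm} and the choice of $m_{3d-1}$,
\[
m_l^{1/2}\le\log m_{l+d-1}\le m_l^2\qquad\text{for }2d\le l\le n+1.
\]
So \eqref{eq:Abel} gives
\[
|\A(m_{l+d-1})-\A(m_l)-1|\le C/\log\log m_l .
\]
The sum of these errors is $o(1)$, because $\A(\log\log m_l)\ge R+l\tau-3$ and $\A^{-1}(x)\ge e^{x-1}$ for $x\ge1$. The initial terms satisfy $\A(m_l)=R+l\tau+o(1)$, and $(d-1)\tau=1$. Hence \eqref{eq:level} holds for $m_{n+d}$.

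\emph{The new vector field.} Let $\mu$ be the mean of $g_{n+1}$, so that $|\mu|\le\eps_{n+1}$ and
\[
g_{n+1}=\mu+c^0e^{ip\cdot z}+\overline{c^0}e^{-ip\cdot z}.
\]
Apply Lemma~\ref{lem:avg} once more, with this $\mu$, with $\omega'=\omega_{n+1}$, and with
\[
f=f_n\pm\eta W-w\,\partial_{\omega_{n+1}-\omega_n}u_n .
\]
This is allowed by \eqref{eq:domega}. We obtain $\lambda$, $c$ and $\Psi$. By \eqref{eq:dc} and \eqref{eq:domega},
\[
|c-c^0|\le e^{-E}\eps_{n+1}^{1-o(1)}=e^{-(2-o(1))E}.
\]
Define
\[
v_{n+1}:=v_n\pm\eta V-\lambda,\qquad G_{n+1}:=H_n\circ\Psi .
\]
By \eqref{eq:pull}, $H_n^*(\omega_{n+1}+v_{n+1}e_d)=\omega_{n+1}+(f-\lambda w)e_d$. Therefore
\[
G_{n+1}^*(\omega_{n+1}+v_{n+1}e_d)=\omega_{n+1}+(g_{n+1}+\varrho')e_d,\qquad\|\varrho'\|_{\sigma_n/10}\le2e^{-7E/4}.
\]
The map $\Phi_{n+1}$ sends $D_{\sigma_{n+1}}$ into $D_{1/(4P_n)}\subset D_{\sigma_n/10}$. By \eqref{eq:model},
\[
f_{n+1}=\frac{\varrho'\circ\Phi_{n+1}}{1+\partial_d\theta_{n+1}}.
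\]
So (c) at step $n+1$ follows from \eqref{eq:jac} and \eqref{eq:newm}.

Finally, $\eps_n^{1/3}\le|a_n|$ by (a), so $|\Phi_n\circ\Psi-\id|\le C|a_n|$ on $D_{2/P_n}$. Thus
\begin{equation}\label{eq:dG}
\|G_{n+1}-G_n\|_{2/P_n}\le Ce^{-\sqrt{P_n}}.
\end{equation}
The Cauchy estimates then give (b) at step $n+1$. This completes the induction.

\subsection{Proof of Theorem~\ref{thm:threshold}(2)}

By \eqref{eq:domega}, $\omega_n$ converges to a vector $\omega$ with $|\omega-\omega_n|\le\eps_n^2$. Since $\|v_{n+1}-v_n\|_n\le2^{-n}+\eps_n$, the functions $v_n$ converge on every strip to a real entire function $v$. Put $X:=\omega+ve_d$.

By \eqref{eq:dG} and the Cauchy estimates, $G_n$ converges in $C^\infty(\Tt^d)$ to a map $h=\id+ue_d$. It is a diffeomorphism by (b). The maps $H_n$ also converge to $h$ in $C^1$, so (c) gives $h^*X=\omega$.

\emph{The vector $\omega$.} Let $n\ge2d$ and $0<|k|\le P_{n+1}^2$. By Lemma~\ref{lem:div}, either $|k\cdot\omega|\ge\eps_n/2$, or $k\in\Zz p_{n+1}$ and $|k\cdot\omega|\ge\eps_{n+1}/2$. In particular $\omega$ is rationally independent.

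Suppose in addition that $|k|>P_n^2$. By (a), in the first case $\log(1/|k\cdot\omega|)\le|k|^{1/2}$. In the second case $|k|\ge P_{n+1}$ and
\[
\log(1/|k\cdot\omega|)\le2P_{n+1}P_n^{-1/3}\le2|k|P_n^{-1/3}.
\]
By \eqref{eq:level} we also have $\A(\log^{[s]}|k|)\le\A(P_n)-(s-\tau)/2$. So \eqref{eq:gap} gives $2\log^{[s]}|k|\le P_n^{1/3}$ for large $n$. Hence $\omega\in\DD_s$.

The same bounds give $\ell_i\le C'+2^{i/2}+\sum_{P_n\le2^i}2P_nP_{n-1}^{-1/3}$ for some constant $C'$. Since $\sum_nP_{n-1}^{-1/3}<\infty$, we get $\beta_0<\infty$. So $\omega$ is a Brjuno vector.

\emph{The conjugacy is not analytic.} Write
\[
u=\theta_n+\gamma_n+(\gamma_n\circ\Phi_n-\gamma_n)+(u-u_n),
\]
and consider the Fourier coefficients at $p_n$. The coefficient of $\theta_n$ has modulus $|a_n|/\kappa_n$. The other three are $o(|a_n|/\kappa_n)$:
\begin{itemize}
\item by (b), the coefficient of $\gamma_n$ is at most $e^{-P_n/P_{n-1}}$;
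\item by (b), $|\gamma_n\circ\Phi_n-\gamma_n|\le o(1)|\theta_n|$ on $\Tt^d$;
\item by Lemma~\ref{lem:avg} and \eqref{eq:dG}, $|u-u_n|\le C\eps_n^{1/3}+Ce^{-\sqrt{P_{n+1}}}$ on $\Tt^d$, and we use (a).
\end{itemize}
Hence $|u_{p_n}|\ge e^{-2\sqrt{|p_n|}}$ for all large $n$, and $u$ is not analytic. Every other conjugacy differs from $h$ by a translation, so none of them is analytic. \qed

\appendix

\section{The local step}

The following statement is a form of the theorem of R\"ussmann and P\"oschel \cite{Ru,Po}.

\begin{proposition}\label{prop:local}
Let $c=1/100$ and $0<\sigma\le1$. Let $Y=\omega+f$ be real analytic, with $\omega\in\rot(Y)$. Suppose that, for some $j$,
\[
|f|_\sigma\le c\,2^{-j}e^{-\ell_j}\qquad\text{and}\qquad\sum_{i>j}2^{-i}(i+\ell_i)\le c\sigma.
\]
Then there is a real analytic map $H$, with $H-\id$ periodic, such that $DH\,\omega=Y\circ H$.
\end{proposition}

\begin{proof}
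For $n\ge0$ let $\eps_n=c\,2^{-n-j}e^{-\ell_j}$. Let $K_n=2^i$, where $i\ge j$ is the largest index with $\eps_n2^ie^{\ell_i}\le c$. If $K_n=2^i$, then $2^n<2^{i+1}e^{\ell_{i+1}}$. So the value $2^i$ is taken at most $2(i+1+\ell_{i+1})$ times, and $\sum_n1/K_n\le4c\sigma$. The widths
\[
\rho_0=\sigma,\qquad\rho_{n+1}=\rho_n-4/K_n
\]
therefore stay above $\sigma/2$.

Suppose that $n$ changes of coordinates have brought $Y$ to the form $\omega+g$, with $|g|_{\rho_n}\le\eps_n$. Write $K=K_n$ and put
\[
u_n:=\sum_{0<|k|\le K}\frac{g_k}{ik\cdot\omega}e^{ik\cdot x}.
\]
Then $|u_n|_{\rho_n}\le c/K$, and $Du_n$ has operator norm at most $c$. So $\id+u_n$ is a diffeomorphism of $\Tt^d$ that maps $D_{\rho_{n+1}}$ into $D_{\rho_n}$. We have $(\id+u_n)^*(\omega+g)=\omega+g'$, where
\[
g'-g_0=(I+Du_n)^{-1}\Big(\sum_{|k|>K}g_ke^{ik\cdot x}+\big(g\circ(\id+u_n)-g\big)-Du_n\,g_0\Big).
\]
In the Banach algebra norm $|\cdot|_{\rho_{n+1}}$, the three terms in the bracket are bounded by
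\[
e^{-4}\eps_n,\qquad\eps_n\sup_{t\ge0}e^{-4t}(e^{ct}-1)\le c\eps_n,\qquad c\eps_n.
\]
So $|g'-g_0|_{\rho_{n+1}}\le\eps_n/8$. Since $\omega\in\rot(\omega+g')$, \eqref{eq:mean} gives $|g_0|\le\eps_n/8$. Thus $|g'|_{\rho_{n+1}}\le\eps_{n+1}$, and the induction continues.

The maps $H_n=(\id+u_0)\circ\dots\circ(\id+u_n)$ are holomorphic on $D_{\sigma/2}$, and $|H_n-\id|\le\sum_lc/K_l$ there. They satisfy $Y\circ H_n=DH_n\,(\omega+O(\eps_{n+1}))$. By Montel's theorem a subsequence converges, together with its derivatives, to the required map $H$.
\end{proof}

\end{document}
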